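# Left-orderability and the Atiyah conjecture for Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Artin group, with arbitrary labels on a finite generating set, is left-orderable and satisfies the strong Atiyah conjecture. In particular, its group algebra over any field has no zero divisors and no nontrivial units. The proofs compare the Coxeter quotient with the action of the group on a surface. The comparison uses the Burau representation together with finite-dimensional representations built from vertex operators.

## 1 Introduction and review

Artin groups are expected to behave like braid groups, although most of them come with no known faithful action on a surface. Two properties of braid groups are the subject of this paper:

- They carry a total order invariant under left multiplication (Dehornoy [De]).
- They satisfy the strong Atiyah conjecture (Linnell–Schick [LS]).

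Bestvina [Be] asked whether Artin groups of finite type are virtually poly-free, and pointed out that the question makes sense in infinite type too. A poly-free group is locally indicable. It is therefore left-orderable and, by [JL], satisfies the strong Atiyah conjecture. So a positive answer would give both properties for a subgroup of finite index. Neither property is known to pass to torsion-free finite extensions in general, and left-orderability does not.

Both properties are known for right-angled Artin groups [LOS] and for other poly-free Artin groups, such as the even ones of FC type [BMP]. Left-orderability is also known for Artin groups that embed in the mapping class group of a surface with boundary [RW], for example those of type $D_n$ [PV]. This method stops at $E_6$, where the natural homomorphism has a kernel [Wa]. See [MR] for a discussion of finite type.

We establish both properties for the whole group, in every type.

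**Main Theorem.** *Let $\mathcal A$ be an Artin group on a finite set, with arbitrary labels in $\{2,3,\dots,\infty\}$.*

- *There is a homomorphism from $\mathcal A$ to the mapping class group of a surface with one boundary component whose kernel is locally indicable (Theorem 4.1).*
- *$\mathcal A$ is left-orderable (Corollary 4.2).*
- *$\mathcal A$ satisfies the strong Atiyah conjecture over $\mathbb C$ (Theorem 4.7).*

It follows that $\mathcal A$ acts faithfully on the line, that Kaplansky's zero divisor and unit conjectures hold for $\mathcal A$ over every field, and that $\mathbb C\mathcal A$ embeds in a skew field.

Here is the idea. The Coxeter quotient of $\mathcal A$ has torsion, so it is of no direct use for either property. The mapping class group is orderable, but it sees only a finite quotient of the Coxeter group. The Burau representation connects the two: at $t=1$ it is the reflection representation, and at $t=-1$ it is part of the homology of the surface. To control what all of these miss, we construct finite-dimensional representations $\mathcal F_d$ that are jointly faithful and that reduce at $q=1$ to representations of the Coxeter group. Deducing nilpotence properties from such a deformation is an idea of Marin [Ma], who applied it to the Krammer representation.

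The proof of faithfulness uses a recent theorem of OpenAI [O], stated below as Theorem 1.1. At present it is available only as a preprint. We do not answer Bestvina's question, and we leave the following open as well.

**Question.** Is some finite sum of the $\mathcal F_d$ faithful? This would make every Artin group linear.

### 1.1 Artin groups and spherical twists

A *graph* $\Gamma$ has a finite vertex set $I$, no loops, and $n_{ij}$ edges between $i$ and $j$. Its Artin group $\mathcal A_\Gamma$ has generators $\sigma_i$, with label $2$, $3$ or $\infty$ according as $n_{ij}=0$, $n_{ij}=1$ or $n_{ij}\ge2$. Let $Q=\bigoplus\mathbb Z\alpha_i$, with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-n_{ij}$. The Coxeter group $W$ acts faithfully on $Q$ by reflections $s_i$. We write $W(m)$ for the kernel of its action on $Q/mQ$.

Let $Z$ be the graded zigzag algebra of $\Gamma$ [HK], with indecomposable projectives $P_i$. It has idempotents in degree 0, two opposite arrows for each edge in degree 1, and one loop at each vertex in degree 2. The group $\mathcal A_\Gamma$ acts on the homotopy category of bounded complexes of graded projectives, with $\sigma_i$ acting by the twist
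$$B_iX=\operatorname{Cone}\big(\operatorname{Hom}^*(P_i,X)\otimes P_i\to X\big).$$

**Theorem 1.1** ([O]). *For every Artin group $\mathcal A$ there are a graph $\Gamma$ and a homomorphism $\mathcal A\to\mathcal A_\Gamma$ with the following property. For each $g\neq1$ in $\mathcal A$ there is a vertex $o$ such that the image of $g$ is a word in the $\sigma_i^{\pm1}$ with $i\ne o$, and $B_gP_o\not\simeq P_o$.*

This is the identity $H(S,1)=A_X$ of [O, §1.2], taken with $X=\emptyset$. The graph is the graph of unfolded vertices of [O, §2], a variant of the construction of Heng–Licata [HL]. A generator of $\mathcal A$ goes to the product of the commuting generators of its color. Two colors with finite label $m$ span a disjoint union of paths with $m-1$ vertices, so the Artin relations hold [Cr].

We make two adjustments. First, replace $\Gamma$ by its bipartite double cover and $\sigma_i$ by $\sigma_{i+}\sigma_{i-}$. The covering functor $P_{i\pm}\mapsto P_i$ carries $B_{i+}B_{i-}$ to $B_i$, so the conclusion persists.

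Second, attach a path with $L$ new vertices to each vertex. This does not change the complexes $B_gP_o$. If $C$ is the old Cartan matrix, the new one has Schur complement $C-\frac{L}{L+1}$, which is nonsingular for all but finitely many $L$.

From now on $\Gamma$ is bipartite, the form on $Q$ is nondegenerate, and $\mathcal A$ is regarded as a subgroup of $\mathcal A_\Gamma$.

### 1.2 Quantum groups

Put $q=v^2$ and $h=v-1$. Let $\mathcal O\subset\mathbb Q(v)$ be the local ring at $v=1$. Let $U$ be the quantum group of $\Gamma$ over $\mathbb Q(v)$, with generators $E_i,F_i,K_i^{\pm1}$ and triangular decomposition $U^-\otimes U^+\otimes U^0$. The $\mathcal O$-subalgebras $U^\pm_{\mathcal O}$ generated by the $E_i$ and by the $F_i$ reduce modulo $h$ to the enveloping algebras $U(\mathfrak n^\pm)$ [Lu1, Ch. 33].

Lusztig's operators $T_i=T'_{i,-1}$ define actions of $\mathcal A_\Gamma$ on $U$ and on every integrable module. They satisfy $T_i(uy)=T_i(u)T_i(y)$ [Lu1, Chs. 37, 39].

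Let $\mathbf f$ be the algebra with generators $\theta_i$ and the quantum Serre relations, graded by weights $|x|\in Q$. Define embeddings $x\mapsto x^\pm$ of $\mathbf f$ in $U$ by
$$\theta_i^-=(1-q^2)F_i,\qquad\theta_i^+=(q^2-1)E_i.$$
Let $\ell_i,r_i$ be the skew derivations with $\ell_i\theta_j=r_i\theta_j=\delta_{ij}$ and
$$\ell_i(xy)=\ell_i(x)y+q^{-(\alpha_i,|x|)}x\ell_i(y),\qquad r_i(xy)=q^{-(\alpha_i,|y|)}r_i(x)y+xr_i(y).$$
Then
$$[\theta_i^+,x^-]=q(1-q^2)\big(r_i(x)^-K_i-K_i^{-1}\ell_i(x)^-\big),\tag{1}$$
and likewise with $+,-$ exchanged and $K_i$ inverted.

There is an algebra isomorphism $t_i:\ker\ell_i\to\ker r_i$ such that, for $x\in\ker\ell_i$,
$$T_ix^-=(t_ix)^-,\quad T_ix^+=q^{(\alpha_i,|x|)}(t_ix)^+,\quad T_i\theta_i^-=\theta_i^+K_i,\quad T_i\theta_i^+=K_i^{-1}\theta_i^-.\tag{2}$$

Let $\mathbf B\ni\theta_i$ be the dual canonical basis of $\mathbf f$. Its $\mathcal O$-span $\mathbf f_{\mathcal O}$ is a subalgebra. The quotient $R=\mathbf f_{\mathcal O}/h$ is the graded dual of $U(\mathfrak n^-)$, so it is a polynomial ring. We grade $R$ by the height of the weight.

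For $b\in\mathbf B$, let $\varepsilon_i(b)$ be the largest $n$ with $\ell_i^nb\ne0$. For this $n$, the element $\ell_i^{\max}b=\ell_i^nb/[n]!$ lies in $\mathbf B$, and together with $n$ it determines $b$. Define $\varepsilon_i^*$ and $r_i^{\max}$ in the same way from $r_i$. By [Lu2, Sa], $t_i$ maps $\mathbf B\cap\ker\ell_i$ onto $\mathbf B\cap\ker r_i$, and
$$|t_ib|=s_i|b|,\qquad \ell_i^{\max}t_ib=r_i^{\max}b.\tag{3}$$

Let $\widehat{\mathbf B}$ be the set of sequences $\mathbf b=(b_m)_{m\in\mathbb Z}$ in $\mathbf B$ with almost all $b_m=1$. Let $\operatorname{ht}\mathbf b$ be the sum of the heights of the $b_m$. Define a permutation $\mathbf b\mapsto\mathbf b'=\tau_i\mathbf b$ by
$$\varepsilon_i^*(b'_m)=\varepsilon_i(b_{m-1}),\qquad r_i^{\max}b'_m=t_i\,\ell_i^{\max}b_m.\tag{4}$$

**Theorem 1.2** (Kashiwara–Kim–Oh–Park [KKOP1, KKOP2]). *There is an algebra $\hat{\mathbf f}$ with embeddings $x\mapsto x_{(m)}$ of $\mathbf f$, for $m\in\mathbb Z$, such that the following hold.*

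1. *The products $P(\mathbf b)=\cdots(b_1)_{(1)}(b_0)_{(0)}(b_{-1})_{(-1)}\cdots$ form a basis.*
2. *There are automorphisms $\hat T_i$ with $\hat T_i(\theta_i)_{(m)}=(\theta_i)_{(m+1)}$, and $\hat T_ix_{(m)}=(t_ix)_{(m)}$ for $x\in\ker\ell_i$.*
3. *There is a basis $G(\mathbf b)$ with $\hat T_iG(\mathbf b)=G(\tau_i\mathbf b)$. The difference $G(\mathbf b)-P(\mathbf b)$ is a $\mathbb Z[q]$-combination of elements $P(\mathbf b')$ of the same weight with $\operatorname{ht}\mathbf b'<\operatorname{ht}\mathbf b$.*

Here $x_{(m)}$ has weight $(-1)^m|x|$. The algebra $\hat{\mathbf f}$ is the bosonic extension, and $G$ is its global basis. In the notation of [KKOP2], $(\theta_i)_{(m)}=q^{1/2}f_{i,m}$.

### 1.3 The Atiyah conjecture

A matrix over $\mathbb CG$ defines an operator $\ell^2(G)^a\to\ell^2(G)^b$, whose kernel has a von Neumann dimension. Call a countable group $G$ *integral* if all these dimensions are integers. For torsion-free $G$ this is the strong Atiyah conjecture. We use four standard facts.

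- **(A1)** If $G$ has an integral subgroup of index $m$, then all the dimensions lie in $\frac1m\mathbb Z$.
- **(A2)** Countable subgroups of torsion-free $p$-adic analytic pro-$p$ groups are integral [FL, JZ].
- **(A3)** If $G$ has a descending chain of normal subgroups with trivial intersection, and the quotients are integral and residually finite, then $G$ is integral [JZ].
- **(A4)** If $G$ maps onto an elementary amenable group and the preimage of every finite subgroup is integral, then $G$ is integral [LS, §2].

Recall that $G$ has the *factorization property* if every homomorphism from $G$ to a finite group factors through a torsion-free elementary amenable group.

**Theorem 1.3** (Genevois, Schreve). *A torsion-free subgroup of finite index in a finitely generated Coxeter group has the factorization property.*

Indeed, by [Ge] a Coxeter group is virtually a virtual retract of a right-angled Coxeter group, hence of a right-angled Artin group. Goodness in the sense of Serre and the factorization property hold for right-angled Artin groups, and they pass to virtual retracts. For good groups with a finite classifying space, the factorization property also passes to torsion-free finite extensions [Sc, FST]. We need Theorem 1.3 only in Section 4.4.

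## 2 The representations $\mathcal F_d$

### 2.1 Definition

We use the zero modes of the vertex operators of Frenkel and Jing [FJ, Ji]. For completeness we check the relations we need.

Let $\mathcal F=\mathbb Q(v)[x_{i,k}:i\in I,\ k\ge1]$, with $\deg x_{i,k}=k$. Its homogeneous pieces $\mathcal F_d$ are finite-dimensional. Let $\partial_{i,k}$ be the derivation with
$$\partial_{i,k}x_{i,k}=k(q^k+q^{-k}),\qquad \partial_{i,k}x_{j,k}=-k\,n_{ij}\quad(j\ne i),$$
which kills $x_{j,l}$ for $l\ne k$. Choose a bimultiplicative function $\epsilon:Q\times Q\to\{\pm1\}$ with $\epsilon(\alpha_i,\alpha_i)=1$ and $\epsilon(\alpha,\beta)\epsilon(\beta,\alpha)=(-1)^{(\alpha,\beta)}$.

On $V=\bigoplus_{\mu\in Q}\mathcal Fe^\mu$ define
$$X_i^\pm(z)\,ye^\mu=\epsilon(\alpha_i,\mu)\,z^{1\pm(\alpha_i,\mu)}\exp\Big(\pm\sum_k\tfrac{v^{\mp k}}kx_{i,k}z^k\Big)\exp\Big(\mp\sum_k\tfrac{v^{\mp k}}k\partial_{i,k}z^{-k}\Big)y\,e^{\mu\pm\alpha_i}.$$
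Let $E_i$ and $F_i$ be the constant terms of $X_i^+(z)$ and $X_i^-(z)$. Let $K_i$ act on $\mathcal Fe^\mu$ by $q^{(\alpha_i,\mu)}$. All these operators preserve the degree $\deg y+\frac12(\mu,\mu)$.

**Proposition 2.1.** *$V$ is an integrable $U$-module.*

*Proof.* The relations involving $K_i$ are clear. In a fixed degree, $(\mu,\mu)$ is bounded above, so only finitely many weights of any $\alpha_i$-string occur. Hence $E_i$ and $F_i$ are locally nilpotent.

Let $N(z,w)$ be the product of the four exponentials in $X_i^+(z)$ and $X_j^-(w)$, with all derivations moved to the right. Suppose $i\ne j$. On $\mathcal Fe^\mu$, the products $X_i^+(z)X_j^-(w)$ and $X_j^-(w)X_i^+(z)$ equal a common signed monomial times
$$\epsilon(\alpha_i,\alpha_j)(z-w)^{n_{ij}}N\qquad\text{and}\qquad\epsilon(\alpha_j,\alpha_i)(w-z)^{n_{ij}}N$$
respectively. These agree, so $[E_i,F_j]=0$.

Suppose $i=j$, and put $m=(\alpha_i,\mu)$. Since $s/((1-qs)(1-q^{-1}s))=\sum_{n\ge1}[n]s^n$, the same computation gives
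$$[X_i^+(z),X_i^-(w)]=(z/w)^m\sum_{n\in\mathbb Z}\frac{q^n-q^{-n}}{q-q^{-1}}(w/z)^n\,N(z,w).$$
Taking the constant term in $w$ evaluates the two halves of the sum at $w=q^{-1}z$ and at $w=qz$. At the first point the terms in the $x_{i,k}$ cancel in $N$, and at the second the terms in the $\partial_{i,k}$ cancel. In both cases $N$ has constant term 1. Thus $[E_i,F_i]=[m]$.

The Serre relations now follow, as in [KMPY, Appendix B]. Let $S$ be the Serre expression of degree $n_{ij}+1$ in $E_i$ and degree 1 in $E_j$. The relations already proved imply $[F_i,S]=0$. Let $y$ be a highest weight vector of weight $r$ for the $i$th copy of $U_q(\mathfrak{sl}_2)$. Then $F_i^{r+1}Sy=0$. But $Sy$ has weight $r+n_{ij}+2$, and $F_i^{r+1}$ is injective in that weight. So $Sy=0$. The vectors $F_i^ky$ span $V$, so $S=0$. The relations among the $F_i$ are proved in the same way. ∎

The operators $T_i$ preserve the degree and the zero weight space $\mathcal Fe^0$. We obtain representations
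$$\rho_d:\mathcal A_\Gamma\to GL(\mathcal F_d).$$
They are of the same kind as the zero weight representations studied in finite type in [MT]. Quantum integers are units in $\mathcal O$, so in the basis of monomials $\rho_d$ has entries in $\mathcal O$.

### 2.2 The limit $v=1$

Write $\bar V$ and $\bar{\mathcal F}$ for the specializations at $v=1$. Then $\bar V$ is the lattice vertex algebra of $Q$ [LL, §6.5], with $x_{i,k}=\alpha_i(-k)$ and $\partial_{i,k}=\alpha_i(k)$. The operators $E_i,F_i$ become the residues of the fields $Y(e^{\pm\alpha_i},z)$. They are therefore derivations of $\bar V$, and they make it an integrable module over the Kac–Moody algebra.

**Lemma 2.2.** *At $v=1$, the generator $\sigma_i$ acts on $\bar{\mathcal F}$ as the algebra automorphism $\alpha(-k)\mapsto(s_i\alpha)(-k)$.*

*Proof.* The operator $T_i$ specializes to $\exp(F_i)\exp(-E_i)\exp(F_i)$. This is an automorphism of the vertex algebra. It sends $\alpha(-1)e^0$ to $(s_i\alpha)(-1)e^0$, and these vectors generate $\bar{\mathcal F}$. ∎

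The next lemma is a case of the nondegeneracy of simple vertex algebras, cf. [Li].

**Lemma 2.3.** *The map $\bar V\otimes\bar V\to\bar V((z))$ given by $a\otimes b\mapsto Y(a,z)b$ is injective.*

*Proof.* Extend the map linearly over $\mathbb Q[z^{\pm1}]$, and let $\mathcal K$ be its kernel. By the commutator formula, $\mathcal K$ is stable under
$$1\otimes\alpha(n)+\sum_{j=0}^n\binom njz^{n-j}\,\alpha(j)\otimes1\qquad(n\ge0).$$
On a given element of $\mathcal K$, the first term vanishes for large $n$, and only boundedly many $j$ contribute. The polynomials $\binom nj$ in $n$ are linearly independent. Hence $\mathcal K$ is stable under each $\alpha(j)\otimes1$ with $j\ge 0$, and then also under each $1\otimes\alpha(n)$.

The form on $Q$ is nondegenerate. So if $\mathcal K\neq0$, these operators produce an element $c(z)\,e^\mu\otimes e^{\mu'}\in\mathcal K$ with $c\ne0$. This is impossible, because $Y(e^\mu,z)e^{\mu'}\ne0$. ∎

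Let $J=\sum_iU(K_i-1)$. This left ideal kills $\mathcal F$.

**Proposition 2.4.** *If $u\in U$ has weight zero and $u\notin J$, then $u$ acts nontrivially on $\mathcal F$.*

*Proof.* Change $u$ modulo $J$ and rescale it, so that it lies in $U^-_{\mathcal O}U^+_{\mathcal O}$ and has a nonzero reduction modulo $h$. Write this reduction as
$$\bar u=\sum_\nu u_\nu,\qquad u_\nu\in U(\mathfrak n^-)_{-\nu}\otimes U(\mathfrak n^+)_\nu.$$
It suffices to show that $\bar u$ acts nontrivially on $\bar{\mathcal F}$.

Choose $\nu$ of maximal height with $u_\nu=\sum_a u_a^-u_a^+\ne0$. Choose $\lambda\in Q$ with every $(\lambda,\alpha_i)$ larger than the height of $\nu$. Then $e^\lambda$ is a highest weight vector and $e^{-\lambda}$ is a lowest weight vector. The component of $\bar u(e^{-\lambda}\otimes e^\lambda)$ of weight $(-\lambda+\nu,\lambda-\nu)$ is
$$\sum_au_a^+e^{-\lambda}\otimes u_a^-e^\lambda.$$
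This is nonzero, because $U(\mathfrak n^-)_{-\nu}$ and $U(\mathfrak n^+)_\nu$ act injectively on $e^\lambda$ and $e^{-\lambda}$ respectively [Ka, Corollary 10.4].

The Lie algebra acts by derivations, so Lemma 2.3 gives $\bar u\,Y(e^{-\lambda},z)e^\lambda\ne0$. The coefficients of $Y(e^{-\lambda},z)e^\lambda$ lie in $\bar{\mathcal F}$. ∎

## 3 Faithfulness

In this section we prove:

**Theorem 3.1.** *For each $g\ne1$ in $\mathcal A$ there is $d$ with $\rho_d(g)\ne1$.*

We fix $g$, a word for it, and a vertex $o$ as in Theorem 1.1. We write $\tau_g$ and $\hat T_g$ for the corresponding products. The plan is to identify the size of the complex $B_gP_o$ with the degree of a polynomial obtained from $T_g(F_o)$.

### 3.1 Complexes and the dual canonical basis

Add the internal and cochain gradings. Our complexes then become objects of the category $\mathcal D$ of perfect dg modules over $Z$. We recall its standard description. Since $\Gamma$ is bipartite, $\mathcal D$ is 2-Calabi–Yau. The $P_i$ are the simple objects in the heart of a bounded t-structure.

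An object of this heart is a twisted complex $\bigoplus M_i\otimes P_i$ whose differential consists of arrows. The equation saying that this differential squares to zero is the preprojective relation. So the heart is the category of finite-dimensional nilpotent modules over the preprojective algebra of $\Gamma$. For objects $M,M'$ of the heart, $\operatorname{Hom}^p(M,M')$ vanishes unless $0\le p\le2$.

In a minimal complex $X$, the summands of total degree $m$ form the module $H^m(X)$. So the number of summands of $X$ is $\sum_m\dim H^m(X)$.

A module $M$ is *rigid* if $\operatorname{Ext}^1(M,M)=0$. Its orbit is then open in Lusztig's nilpotent variety, and the closure of the orbit is an irreducible component. By Kashiwara–Saito [KS], these components correspond to the elements of $\mathbf B$. So $M$ has a label $b(M)\in\mathbf B$, whose weight is the dimension vector of $M$. The correspondence has the following properties.

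- The $i$-top of $M$ (its largest quotient that is a sum of copies of $P_i$) has dimension $\varepsilon_i(b(M))$. The kernel of the map onto it is rigid, with label $\ell_i^{\max}b(M)$.
- The $i$-socle of $M$ has dimension $\varepsilon_i^*(b(M))$. The quotient by it is rigid, with label $r_i^{\max}b(M)$.

Suppose $X\in\mathcal D$ satisfies $\operatorname{Hom}^1(X,X)=0$. Consider the spectral sequence
$$E_2^{p,r}=\bigoplus_m\operatorname{Hom}^p(H^mX,H^{m+r}X)\ \Rightarrow\ \operatorname{Hom}^{p+r}(X,X).$$
Only the columns $p=0,1,2$ are nonzero, so the middle column survives. Hence every $H^mX$ is rigid. Put $\mathbf b(X)=(b(H^mX))_m$.

**Lemma 3.2.** *For such $X$ we have $\mathbf b(B_iX)=\tau_i\mathbf b(X)$.*

*Proof.* Note that $B_iP_i=P_i[-1]$. First let $M$ be rigid with zero $i$-top, so that $\operatorname{Hom}^2(P_i,M)=0$. The triangle defining $B_iM$ shows that $B_iM$ is a module and gives an exact sequence
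$$0\to M/\operatorname{soc}_iM\to B_iM\to\operatorname{Ext}^1(P_i,M)\otimes P_i\to0.$$
The module $B_iM$ is rigid, and its dimension vector is $s_i$ applied to that of $M$. Its $i$-socle is zero, since $\operatorname{Hom}(P_i,B_iM)=\operatorname{Hom}(P_i[1],M)=0$. The submodule $M/\operatorname{soc}_iM$ has zero $i$-top, so $\ell_i^{\max}b(B_iM)=r_i^{\max}b(M)$. By (3), $b(B_iM)=t_ib(M)$.

For general $X$, write
$$0\to M_m\to H^mX\to P_i^{\,n_m}\to0,$$
where $M_m$ has zero $i$-top. Then $X$ has a filtration with successive factors
$$\dots,\ P_i^{\,n_{m-1}}[1-m],\ M_m[-m],\ P_i^{\,n_m}[-m],\ \dots$$
After we apply $B_i$, these factors are still shifted modules, in nondecreasing cohomological degree. This gives exact sequences
$$0\to P_i^{\,n_{m-1}}\to H^m(B_iX)\to B_iM_m\to0.$$
The first term is the $i$-socle of the middle term. Comparing with (4) proves the lemma. ∎

Let $\mathbf b=\mathbf b(B_gP_o)$. The sequence $\mathbf b(P_o)$ has $\theta_o$ in position 0 and $1$ elsewhere, and its global basis element is $(\theta_o)_{(0)}$. Lemma 3.2 and Theorem 1.2 give
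$$\hat T_g(\theta_o)_{(0)}=G(\mathbf b),\qquad\operatorname{ht}\mathbf b>1.\tag{5}$$
To see the inequality, note that twists at vertices other than $o$ never cancel the original summand $P_o$. So a minimal complex for $B_gP_o$ with just one summand would be $P_o$ itself.

### 3.2 A commutative limit

We pass from $\hat{\mathbf f}$ to $U$ through the Poisson limit of De Concini, Kac and Procesi [DKP]. Put $\{x,y\}=(xy-yx)/h$. Let $\mathbf f'$ be the smallest $\mathcal O$-subalgebra of $\mathbf f$ that contains the $\theta_i$ and is closed under this bracket. Since $R$ is commutative, $\mathbf f'\subset\mathbf f_{\mathcal O}$.

The element $\ell_i\{x,y\}$ equals $\{\ell_ix,y\}+\{x,\ell_iy\}$ plus an $\mathcal O$-combination of $x\ell_i(y)$ and $y\ell_i(x)$. So $\mathbf f'$ is stable under $\ell_i$, and likewise under $r_i$. For $y\in\ker\ell_i$, the element $\ell_i^n(\theta_i^ny)$ is a unit of $\mathcal O$ times $y$. Induction on the order of nilpotence of $\ell_i$, and of $r_i$, gives
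$$\mathbf f'=\bigoplus_n\theta_i^n(\mathbf f'\cap\ker\ell_i)=\bigoplus_n(\mathbf f'\cap\ker r_i)\theta_i^n.\tag{6}$$

**Lemma 3.3.** *The module $U'=(\mathbf f')^-(\mathbf f')^+\mathcal O[K_i^{\pm1}:i\in I]$ is a subalgebra of $U$. It is commutative modulo $h$ and stable under each $T_i^{\pm1}$.*

*Proof.* Let $\mathcal S$ be the set of $x\in U'$ with $xU'\subset U'$ and $\{x,U'\}\subset U'$. For such $x$ we also have $U'x\subset U'$. By (1), $\mathcal S$ contains the $\theta_i^\pm$ and the $K_i^{\pm1}$.

The Leibniz rule shows that $\mathcal S$ is closed under products. The Jacobi identity and the formula $\{x,y\}u=\{x,yu\}-y\{x,u\}$ show that it is closed under brackets. Hence $\mathcal S=U'$. It follows that $U'$ is the smallest $\mathcal O$-subalgebra that contains the $\theta_i^\pm,K_i^{\pm1}$ and is closed under brackets.

It remains to check that $T_i^{\pm1}$ sends these generators into $U'$. For $j\neq i$, the element $T_i^{\pm1}\theta_j^-$ is, up to a unit of $\mathcal O$, an $n_{ij}$-fold $q$-commutator of $\theta_j^-$ with $\theta_i^-$, divided by $h^{n_{ij}}$. So it lies in $U'$, and the same holds for $\theta_j^+$. The other generators are immediate from (2). ∎

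Since $U'\cap U^-=(\mathbf f')^-$, the map $t_i$ sends $\mathbf f'\cap\ker\ell_i$ onto $\mathbf f'\cap\ker r_i$. Let $\hat{\mathbf f}'\subset\hat{\mathbf f}$ be the span of the ordered products $\cdots(x_1)_{(1)}(x_0)_{(0)}\cdots$ with all $x_m\in\mathbf f'$. By (6) and Theorem 1.2(2), it is stable under each $\hat T_i^{\pm1}$.

Define an $\mathcal O$-linear map
$$\pi:\hat{\mathbf f}'\to U'/(h,\ K_i-1:i\in I)$$
by sending an ordered product to the product of the $x_m^-$ for $m$ even and the $x_m^+$ for $m$ odd. The target is commutative, so (2) and (6) give $\pi\hat T_i=T_i\pi$.

The target is isomorphic to $(\mathbf f'/h)\otimes(\mathbf f'/h)$, and so it maps to the polynomial ring $R\otimes R$. We obtain a ring homomorphism $\psi:U'\to R\otimes R$. By the triangular decomposition, $\psi$ vanishes on $U'\cap J$.

*Proof of Theorem 3.1.* By (5), $\psi(T_g\theta_o^-)$ is the image of $G(\mathbf b)$ in $R\otimes R$. By Theorem 1.2(3), this image is a product of the reductions of the $b_m$, plus terms of smaller degree. The product is nonzero, since $R\otimes R$ is a domain. Thus $\psi(T_g\theta_o^-)$ has degree exactly $\operatorname{ht}\mathbf b$. Shifting all positions by one gives the same conclusion for $\psi(T_g\theta_o^+)$.

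Put $u=\theta_o^-\theta_o^+$. Then $\psi(T_gu)$ has degree $2\operatorname{ht}\mathbf b>2$, whereas $\psi(u)$ has degree 2. So $T_gu-u$ is an element of weight zero that is not in $J$. By Proposition 2.4 it acts nontrivially on some $\mathcal F_d$. On that space $T_gu$ acts as $\rho_d(g)\,u\,\rho_d(g)^{-1}$. Hence $\rho_d(g)\ne1$. ∎

## 4 Applications

### 4.1 The surface and the Burau representation

Order the set $I$. Take an annulus with oriented core $c_i$ for each $i$. For $i<j$, plumb the $i$th and $j$th annuli along $n_{ij}$ squares, so that $c_i\cdot c_j=n_{ij}$. Glue one connected planar surface to all the boundary circles, leaving a single circle free. Call the result $\Sigma$.

Sending $\sigma_i$ to the Dehn twist about $c_i$ defines a homomorphism
$$\varphi:\mathcal A_\Gamma\to\operatorname{Mod}(\Sigma,\partial\Sigma),$$
as in [PV, CP]. For each $i$ there is a curve in $\Sigma$ that meets $c_i$ once and misses the other $c_j$. So $\alpha_i\mapsto[c_i]$ identifies $Q$ with a direct summand of $H_1(\Sigma;\mathbb Z)$.

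The *Burau representation* $\beta_t$ on $Q\otimes\mathbb Z[t^{\pm1}]$ is defined by
$$\sigma_i\alpha_i=-t\alpha_i,\qquad\sigma_i\alpha_j=\alpha_j+n_{ij}\alpha_i\quad(i<j),\qquad\sigma_i\alpha_j=\alpha_j+t\,n_{ij}\alpha_i\quad(i>j).$$
Then $\beta_1$ is the reflection representation of $W$. For the appropriate handedness of the twists, $\beta_{-1}$ is the action on $Q\subset H_1(\Sigma;\mathbb Z)$. In particular, $\beta_1\equiv\beta_{-1}$ modulo 2.

### 4.2 Left-orderability

**Theorem 4.1.** *The kernel $\mathcal K$ of $\varphi|_{\mathcal A}$ has a normal subgroup $\mathcal K_1$ such that $\mathcal K_1$ and $\mathcal K/\mathcal K_1$ are both residually torsion-free nilpotent. In particular, $\mathcal K$ is locally indicable.*

*Proof.* Let $\mathcal K_1=\mathcal K\cap\ker\beta_t$. Since $\beta_{-1}$ is trivial on $\mathcal K$, the quotient $\mathcal K/\mathcal K_1$ is a group of matrices congruent to 1 modulo $t+1$. Reduction modulo the powers of $t+1$ shows that it is residually torsion-free nilpotent.

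Setting $t=1$ shows that $\mathcal K_1$ has trivial image in $W$. By Lemma 2.2, each $\rho_d$ sends $\mathcal K_1$ to matrices over $\mathcal O$ that are congruent to 1 modulo $h$. Reduction modulo the powers of $h$, together with Theorem 3.1, shows that $\mathcal K_1$ is residually torsion-free nilpotent. ∎

**Corollary 4.2.** *$\mathcal A$ is left-orderable.*

*Proof.* Residually torsion-free nilpotent groups are left-orderable, and so is $\operatorname{Mod}(\Sigma,\partial\Sigma)$ [RW]. Left-orderability passes to subgroups and to extensions. ∎

### 4.3 $p$-adic closures

We now turn to the Atiyah conjecture. We treat one prime at a time, as in [LS]. Approximation by $p$-adic analytic groups goes back to [FL], and is applied to outer automorphism groups in [FN].

A *$p$-closure* of a group $G$ is a homomorphism with dense image $G\to C$, where $C$ is a compact $p$-adic analytic group with no element of order $p$. It *dominates* a representation of $G$ over $\mathbb Z_p$ if that representation extends continuously to $C$.

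**Proposition 4.3.** *Suppose $G\le\mathcal A$ has a $p$-closure that dominates the reflection representation on $Q\otimes\mathbb Z_p$. Then $G$ has an integral subgroup of finite index prime to $p$.*

*Proof.* A Sylow pro-$p$ subgroup of $C$ is open, torsion-free, and of index prime to $p$. Replace $C$ by this subgroup and $G$ by its preimage. We show that $G$ is then integral.

Fix $d$ and let $\rho=\rho_0\oplus\dots\oplus\rho_d$. By Lemma 2.2, the specialization of $\rho$ at $v=1$ has integer matrices and extends continuously to $C$. Choose a transcendental $v_0\in\mathbb Z_p$ close to 1. If it is close enough, each $\rho(\sigma_i^{\pm1})$ has entries in $\mathbb Z_p$ at $v=v_0$, and is congruent modulo $p^2$ to its value at $v=1$.

Let $C_d$ be the closure of $G$ in $C\times GL_N(\mathbb Z_p)$, where $N=\dim\rho$ and we use $\rho$ at $v=v_0$. The kernel of $C_d\to C$ consists of matrices congruent to 1 modulo $p^2$. Hence $C_d$ is a torsion-free $p$-adic analytic pro-$p$ group.

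The kernel of $G\to C_d$ is $\ker(G\to C)\cap\ker\rho$. By Theorem 3.1, these kernels form a descending chain with trivial intersection. Now apply (A2) and (A3). ∎

Surfaces supply $p$-closures.

**Lemma 4.4.** *Let $S$ be a compact connected oriented surface with one boundary component, and let $G\to\operatorname{Mod}(S,\partial S)$ be a homomorphism. Then $G$ has a $p$-closure that dominates $H_1(S;\mathbb Z_p)$.*

*Proof.* Let $\Pi$ be the pro-$p$ completion of the free group $\pi_1(S)$, based on the boundary. Let $\zeta\in\Pi$ be the boundary loop, and let $\gamma_n$ be the lower central series of $\Pi$. The closure $C_n$ of $G$ in $\operatorname{Aut}(\Pi/\gamma_n)$ is a compact $p$-adic analytic group. For $n\ge2$ it dominates $H_1(S;\mathbb Z_p)$.

The kernel of $C_{n+1}\to C_n$ is torsion-free for $n\geq 2$. So the compact sets of elements of order $p$ in the $C_n$ form an inverse system. If none of them is empty, then $\Pi$ has an automorphism of order $p$ that fixes $\zeta$.

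The fixed subgroup of an automorphism of order $p$ of a finitely generated free pro-$p$ group is a free factor [Sd, HRZ]. But $\zeta$ lies in no proper free factor, because its class in $\gamma_2/\gamma_3=\Lambda^2H_1(S;\mathbb Z_p)$ is nondegenerate. This is a contradiction, so some $C_n$ has no element of order $p$. ∎

**Lemma 4.5.** *For every prime $p$, the group $\mathcal A$ has a $p$-closure through which its action on $Q/2Q$ factors continuously.*

*Proof.* Let $\tilde\Sigma\to\Sigma$ be the cover with deck group $H=H_1(\Sigma;\mathbb Z/2)$. Choose one of its boundary circles, and index all of them by $H$ so that this one has index 0. A homeomorphism of $\Sigma$ fixing $\partial\Sigma$ has a unique lift fixing the chosen circle pointwise. The lift permutes the other circles according to the action on $H$, and it respects their identifications with $\partial\Sigma$.

Cap each of the other circles with a one-holed torus, and call the result $S$. We obtain a homomorphism $\operatorname{Mod}(\Sigma,\partial\Sigma)\to\operatorname{Mod}(S,\partial S)$. The action on $H_1(S;\mathbb Z/p)$ determines the permutation of the tori. It therefore determines the action on $H$, and hence the action on $Q/2Q\subset H$. Apply Lemma 4.4 to $S$. ∎

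### 4.4 Proof of the Atiyah conjecture

The two points $t=\pm1$ are 2-adically close. This settles the prime 2.

**Proposition 4.6.** *$\mathcal A$ has an integral subgroup of odd index.*

*Proof.* Let $\mathcal A\to C$ be a 2-closure dominating $H_1(\Sigma;\mathbb Z_2)$. Put $n=|I|$, choose $N$ with $2^N>2n$, and let
$$\Lambda=\mathbb Z_2[t]/(t^2-1)^N.$$
Let $C'$ be the closure of $\mathcal A$ in $C\times GL_n(\Lambda)$, using $\beta_t$ in the second factor. It is a compact 2-adic analytic group, and it dominates $\beta_1$. By Proposition 4.3, it suffices to show that $C'$ has no element of order 2.

Such an element has the form $(1,M)$ with $M^2=1$. Its first coordinate is trivial, so $M$ specializes to the identity at $t=-1$.

The ring $\Lambda$ embeds in the product of the local rings $\Lambda_\pm=\mathbb Q_2[t]/(t\mp1)^N$. Over each of these, $M$ is diagonalizable with eigenvalues $\pm1$. Its trace in $\Lambda_\pm$ is therefore an integer $m_\pm$ with $|m_\pm|\le n$, and $m_-=n$.

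Lift $\operatorname{tr}M$ to a polynomial in $\mathbb Z_2[t]$. This polynomial is congruent to $m_+$ modulo $(t-1)^N$ and to $n$ modulo $(t+1)^N$. Evaluating at $t=1$ gives $m_+\equiv n\pmod{2^N}$. So $m_+=n$. Thus $M$ is the identity over both $\Lambda_+$ and $\Lambda_-$, and $M=1$. ∎

**Theorem 4.7.** *$\mathcal A$ is integral.*

*Proof.* Let $r$ be the odd index given by Proposition 4.6. By Minkowski's lemma, $W(4)$ is torsion-free. By Theorem 1.3, it has a normal subgroup $W_0\subset W(4r)$ such that $W(4)/W_0$ is torsion-free and elementary amenable. After intersecting the finitely many conjugates of $W_0$, we may assume that it is normal in $W$. Then $W/W_0$ is elementary amenable, and each of its finite subgroups injects into $W/W(4)$.

Let $\Phi$ be a finite subgroup of the image of $\mathcal A$ in $W/W_0$, and let $\mathcal A_\Phi\le\mathcal A$ be its preimage. By (A4), it suffices to show that $\mathcal A_\Phi$ is integral. Its dimensions lie in $\frac1r\mathbb Z$ by (A1). So it is enough to find, for each prime $p$ dividing $r$, an integral subgroup of $\mathcal A_\Phi$ of finite index prime to $p$.

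Let $G\le\mathcal A_\Phi$ be the preimage of a Sylow $p$-subgroup of $\Phi$. Since $p$ is odd and $W(2)/W(4)$ is a 2-group, this Sylow subgroup acts faithfully on $Q/2Q$. Therefore
$$\text{an element of }G\text{ acting trivially on }Q/2Q\text{ maps into }W_0\subset W(p).\tag{7}$$

Let $\mathcal A\to C$ be the $p$-closure of Lemma 4.5. Let $C'$ be the closure of $G$ in $C\times GL(Q\otimes\mathbb Z_p)$. Suppose $(c,M)\in C'$ has order $p$. Then $c=1$, so $(c,M)$ is a limit of elements of $G$ acting trivially on $Q/2Q$. By (7), $M\equiv1\pmod p$. For odd $p$ this congruence subgroup is torsion-free, which is a contradiction.

Thus $C'$ is a $p$-closure of $G$ dominating the reflection representation. Proposition 4.3 gives an integral subgroup of $G$ of index prime to $p$. Its index in $\mathcal A_\Phi$ is also prime to $p$. ∎

Since $\mathcal A$ is torsion-free by Corollary 4.2, this completes the proof of the Main Theorem.

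## References

[Be] M. Bestvina, *Non-positively curved aspects of Artin groups of finite type*, Geom. Topol. 3 (1999) 269–302.

[BMP] R. Blasco-García, C. Martínez-Pérez, L. Paris, *Poly-freeness of even Artin groups of FC type*, Groups Geom. Dyn. 13 (2019).

[CP] J. Crisp, L. Paris, *The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group*, Invent. Math. 145 (2001).

[Cr] J. Crisp, *Injective maps between Artin groups*, in: Geometric group theory down under, de Gruyter (1999).

[De] P. Dehornoy, *Braid groups and left distributive operations*, Trans. Amer. Math. Soc. 345 (1994).

[DKP] C. De Concini, V. Kac, C. Procesi, *Quantum coadjoint action*, J. Amer. Math. Soc. 5 (1992).

[FJ] I. Frenkel, N. Jing, *Vertex representations of quantum affine algebras*, Proc. Nat. Acad. Sci. USA 85 (1988).

[FL] D. Farkas, P. Linnell, *Congruence subgroups and the Atiyah conjecture*, Contemp. Math. 420 (2006).

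[FN] S. Fisher, A. Ng, *Outer automorphism groups and the Atiyah conjecture*, preprint.

[FST] S. Friedl, K. Schreve, S. Tillmann, *Thurston norm via Fox calculus*, Geom. Topol. 21 (2017).

[Ge] A. Genevois, *Rotation groups virtually embed into right-angled rotation groups*, preprint (2024).

[HK] R. Huerfano, M. Khovanov, *A category for the adjoint representation*, J. Algebra 246 (2001).

[HL] E. Heng, A. Licata, *Stability conditions on Calabi–Yau categories associated to Coxeter groups*, preprint (2024).

[HRZ] W. Herfort, L. Ribes, P. Zalesskii, *p-extensions of free pro-p groups*, Forum Math. 11 (1999).

[Ji] N. Jing, *Quantum Kac–Moody algebras and vertex representations*, Lett. Math. Phys. 44 (1998).

[JL] A. Jaikin-Zapirain, D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).

[JZ] A. Jaikin-Zapirain, *The base change in the Atiyah and the Lück approximation conjectures*, Geom. Funct. Anal. 29 (2019).

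[Ka] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press (1990).

[KKOP1] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Global bases for bosonic extensions of quantum unipotent coordinate rings*, preprint (2024).

[KKOP2] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Braid symmetries on bosonic extensions*, arXiv:2408.07312.

[KMPY] M. Kashiwara, T. Miwa, J.-U. Petersen, C. M. Yung, *Perfect crystals and q-deformed Fock spaces*, Selecta Math. 2 (1996).

[KS] M. Kashiwara, Y. Saito, *Geometric construction of crystal bases*, Duke Math. J. 89 (1997).

[Li] H. Li, *Simple vertex operator algebras are nondegenerate*, J. Algebra 267 (2003).

[LL] J. Lepowsky, H. Li, *Introduction to vertex operator algebras and their representations*, Birkhäuser (2004).

[LOS] P. Linnell, B. Okun, T. Schick, *The strong Atiyah conjecture for right-angled Artin and Coxeter groups*, Geom. Dedicata 158 (2012).

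[LS] P. Linnell, T. Schick, *Finite group extensions and the Atiyah conjecture*, J. Amer. Math. Soc. 20 (2007).

[Lu1] G. Lusztig, *Introduction to quantum groups*, Birkhäuser (1993).

[Lu2] G. Lusztig, *Braid group action and canonical bases*, Adv. Math. 122 (1996).

[Ma] I. Marin, *Residual nilpotence for generalizations of pure braid groups*, arXiv:1111.5601.

[MR] J. Mulholland, D. Rolfsen, *Local indicability and commutator subgroups of Artin groups*, preprint (2006).

[MT] J. Millson, V. Toledano Laredo, *Casimir operators and monodromy representations of generalised braid groups*, arXiv:math/0305062.

[O] OpenAI, *Parabolic intersections in Artin groups*, preprint (23 September 2026), github.com/openai/math.

[PV] B. Perron, J.-P. Vannier, *Groupe de monodromie géométrique des singularités simples*, Math. Ann. 306 (1996).

[RW] C. Rourke, B. Wiest, *Order automatic mapping class groups*, Pacific J. Math. 194 (2000).

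[Sa] Y. Saito, *PBW basis of quantized universal enveloping algebras*, Publ. RIMS 30 (1994).

[Sc] K. Schreve, *The strong Atiyah conjecture for virtually cocompact special groups*, Math. Ann. 359 (2014).

[Sd] C. Scheiderer, *The structure of some virtually free pro-p groups*, Proc. Amer. Math. Soc. 127 (1999).

[Wa] B. Wajnryb, *Artin groups and geometric monodromy*, Invent. Math. 138 (1999).
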